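\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\bA}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Functorial resolution by local volume. Klt compactification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex variety and $V\subset X$ a dense open subset with klt singularities. We construct a proper morphism $Y\to X$ from a Deligne--Mumford stack which is an isomorphism over $V$ and creates no singularity of smaller normalized volume than those of $V$. The complement of $V$ is a union of Cartier divisors. All their intersections are klt, and their volume densities obey the same bound.

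For smooth $V$ this is log resolution in its orbifold form. In general it compactifies every klt variety with no loss of local volume. The proof rests on a functorial resolution algorithm for klt pairs whose leading invariant is the normalized volume.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By the theorems of Nagata and Hironaka \cite{Hi}, a smooth variety can be completed by a simple normal crossing divisor. For a singular variety $V$ one would like a completion whose points at infinity are as mild as the points of $V$. Some completion $X$ always exists, so this is a problem of partial resolution: one has to improve $X$ without touching $V$.

Good answers are known when the singularities of $V$ have explicit local models. Koll\'ar \cite{Ko} raised the problem for normal crossings, and Bierstone--Milman \cite{BM} found the singularities that must be added in low dimension. W\l odarczyk \cite{W1}, whose paper is our starting point, considered partial resolutions with no new types of singularities and constructed them for extendable toroidal embeddings. If stacks are allowed, normal crossings can be preserved in every dimension, by Belotto da Silva--Bierstone \cite{BB}, W\l odarczyk \cite{W3} and Abramovich--Temkin \cite{AT}.

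This paper treats all Kawamata log terminal (klt) singularities. They have no list of local models, and since they have moduli, new singularities cannot be avoided (Section \ref{s:counter}). The minimal model program \cite{BCHM} gives a klt completion, but no bound on its singularities in terms of those of $V$. The classical resolution algorithms do not even stay among normal varieties (Section \ref{s:compare}).

We measure a klt singularity by the normalized volume of Li \cite{Li}. The \emph{density} of an $n$-dimensional klt pair $(X,\Delta)$ at a point $x$ is
$$\Theta(x)=n^{-n}\inf_v A_{X,\Delta}(v)^n\vol(v),$$
where $v$ runs over the valuations centered at $x$ and $A$ is the log discrepancy. It equals $1$ exactly at the smooth points outside $\Delta$. In fixed dimension and with fixed coefficients, a lower bound on $\Theta$ bounds the singularity up to degeneration. In particular it bounds the multiplicity and the embedding dimension \cite{XZ3}.

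\begin{theorem}\label{th:main}
Let $X$ be a complex variety, $V\subset X$ a dense open subset, and $\Delta$ an effective $\QQ$-divisor on $V$ such that $(V,\Delta)$ is klt. Let $\theta_0$ be the smallest density of $(V,\Delta)$. There is a normal Deligne--Mumford stack $Y$ with a proper birational morphism $f:Y\to X$ such that:
\begin{enumerate}
\item $f$ is an isomorphism over $V$, and the coarse space of $Y$ is projective over $X$.
\item $(Y,\Delta_Y)$ is klt, where $\Delta_Y$ is the closure of $\Delta$.
\item $Y\smallsetminus V$ is a union of Cartier divisors $E_1,\dots,E_k$. Every nonempty intersection $E_J=\bigcap_{j\in J}E_j$ is normal of codimension $|J|$, and $(E_J,\Delta_Y|_{E_J})$ is klt.
\item $Y$ and all the $E_J$ have density at least $\theta_0$ at every point.
\item Let $\Theta_E(y)$ be the density at $y$ of the smallest $E_J$ through $y$, where $E_\emptyset=Y$. For every $\theta$, each connected component of $\{\Theta_E\le\theta\}$ meets $V$.
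\end{enumerate}
\end{theorem}

When $\theta_0=1$, conditions (3) and (4) say that $Y$ is smooth and $E$ has simple normal crossings. Condition (5) takes the place of the saturation property in \cite{W1}. Applied to a family of cones, the theorem also yields the existence of limits of K-semistable Fano cones, which is the properness theorem of Odaka \cite{O1} (Remark \ref{r:proper}).

Theorem \ref{th:main} is obtained by running a resolution algorithm away from $V$. When run to the end, the algorithm gives the following result. Here $E$ denotes the collection of exceptional divisors.

\begin{theorem}\label{th:alg}
For every complex klt pair $(X,\Delta)$ there is a sequence of stack-theoretic weighted blow-ups $X_m\to\dots\to X_0=X$ such that:
\begin{enumerate}
\item Every $X_l$, with the strict transform of $\Delta$, is klt, and so is every intersection of exceptional divisors.
\item Each center is smooth and lies in the locus where $\Theta_E$ is smallest. The smallest value of $\Theta_E$ never decreases.
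\item $X_m$ is smooth, $E$ has simple normal crossings, and the preimage of $\Delta$ is contained in $E$.
\item The sequence commutes with smooth morphisms, after empty blow-ups are omitted.
\end{enumerate}
\end{theorem}

Thus the density can play the role that the Hilbert--Samuel function plays for Hironaka. To find the center at $x$, we start from the valuation that minimizes the normalized volume. Its graded ring may split off some polynomial variables. We lower their weights until they enter the equations, split again, and continue. A K-semistable cone has no derivations of negative degree other than translations, and this leaves no choice at any step.

Lowering weights under the control of derivations of negative degree is the method of McQuillan and Marzo \cite{Mc} for ideals on smooth varieties; resolution by weighted blow-ups was found independently in \cite{ATW}. Our centers are adapted to the boundary in the manner of \cite{W2,ABQTW}. The proof that the invariant drops follows the torus action argument of those papers.

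From K-stability we use the stable degeneration theorem, the boundedness theorem of Xu--Zhuang \cite{XZ3}, and Chen's theorem on families of constant volume \cite{Ch}. The closest earlier use of the volume is due to Odaka \cite{O1,O2}. He modifies a family over a curve so that the volume of the central fiber increases; compare also \cite{BHLX}. These inputs depend on Hironaka's theorem, so we do not obtain a new proof of it.

In Section \ref{s:main} we deduce the main theorems from the existence of a canonical center. Section \ref{s:cones} collects the facts about cones. Section \ref{s:frames} constructs the center in a complete local ring. Section \ref{s:global} globalizes it and shows that its blow-up lowers the invariant. The last two sections contain examples.

\section{Main results}\label{s:main}

\subsection{Klt pairs with boundary}
We work over $\CC$, and points are closed. Stacks are separated Deligne--Mumford stacks of finite type. Local notions, including the density, are taken on \'etale charts.

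Fix positive rational numbers $\kappa_1,\dots,\kappa_r$. A \emph{pair} is a normal stack $X$ of pure dimension with generically trivial ideal sheaves $I_1,\dots,I_r$. Its divisor is $\Delta=\sum\kappa_i[I_i]$, where $[I]$ is the divisorial part of $V(I)$. We put $I_0=0$. An ordinary pair is the case where the $I_i$ are ideals of prime divisors. We keep the ideals because they restrict and degenerate better than divisors do.

\begin{definition}
A \emph{boundary} on a klt pair $X$ is a collection $E=(E_1,\dots,E_k)$ of effective Cartier divisors with the following property at every point $x$. The equations $t$ of the $E_j$ through $x$ form a regular sequence on each nonzero $\cO_{X,x}/I_i$, and the \emph{stratum} $N_x=V(t)$, with the restricted ideals, is a klt pair at $x$. We write $\Theta_E(x)$ for the density of $N_x$ at $x$.
\end{definition}

By inversion of adjunction this condition on $x$ is open, and all the $E_J$ are klt. Lemma \ref{l:semi} shows that $\Theta_E$ is lower semicontinuous with finitely many values, and that every $E_J$ through $x$ has density at least $\Theta_E(x)$ at $x$.

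Let $(F^m)_{m\in\mathbb Z}$ be a decreasing multiplicative filtration by ideals, with $F^m=\cO_X$ for $m\le0$ and with finitely generated Rees algebra. Put
\begin{equation}\label{e:rees}
\mathcal X=\Spec_X\bigoplus_{m\in\mathbb Z}F^mh^{-m},
\end{equation}
and let $\mathcal X_+$ be the complement of the zero set of the summands with $m>0$. The \emph{weighted blow-up} with center $V(F^1)$ is $[\mathcal X_+/\Gm]$; see \cite{ATW,W2}. It is proper over $X$ and an isomorphism outside the center. Its coarse space is projective over that of $X$, and its exceptional divisor is $h=0$. We always replace the $I_i$ and the $E_j$ by their strict transforms.

\subsection{The canonical center}
The following theorem is proved in Section \ref{s:global}.

\begin{theorem}\label{th:center}
There is a function $\inv$ on the points of klt pairs with boundary, with values in a lexicographically ordered set, such that:
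\begin{enumerate}
\item The first entry of $\inv$ is $1/\Theta_E$. The function is preserved by smooth pull-back, and its values in a given dimension are well ordered.
\item On every $(X,E)$ it attains its maximum along a smooth closed substack $Z$.
\item Suppose that $\Theta_E<1$ on $Z$. There is a weighted blow-up $X'\to X$ with center $Z$ such that $X'$ is klt, the strict transforms of the $E_j$ and the exceptional divisor form a boundary, and
$$\max\nolimits_{X'}\inv<\max\nolimits_X\inv.$$
It commutes with smooth morphisms whose image meets $Z$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:alg}]
Start with the empty boundary and apply (3) as long as possible. By (1) the process stops, and then $\Theta_E=1$ everywhere. So all strata are smooth and the strict transform of $\Delta$ is zero. The latter means that the preimage of $\Delta$ lies in $E$.
\end{proof}

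\begin{corollary}
The level sets of $\inv$ partition every klt pair into finitely many smooth locally closed subsets of constant density. The partition is compatible with smooth morphisms.
\end{corollary}
\begin{proof}
Remove $Z$ and repeat. By well ordering this stops.
\end{proof}

\subsection{Desingularization except for a klt subset}

\begin{proof}[Proof of Theorem \ref{th:main}]
\textbf{Step 1. A klt model.} After blowing up and normalizing, we may assume that $X$ is normal and that $X\smallsetminus V$ is the support of an effective Cartier divisor $B$. Take a projective log resolution $\pi:W\to X$ of $X$ and the closure of $\Delta$. Let $\Delta_W$ be the strict transform of $\Delta$ plus $(1-\eta)$ times the sum of the exceptional divisors that meet $\pi^{-1}(V)$.

For small rational $\eta>0$, the divisor $K_W+\Delta_W-\pi^*(K_V+\Delta)$ is effective and exceptional over $V$. By \cite[Theorem 1.2]{BCHM}, the klt pair $(W,\Delta_W)$ has a log canonical model over $X$. Over $V$ this model is $V$ itself, so its divisor is the closure of $\Delta$. We replace $X$ by this model.

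Add the ideal of $B$ to the list of ideals, with a coefficient so small that the pair remains klt. Take the empty boundary.

\textbf{Step 2. The blow-ups.} Suppose that (5) fails on the current model, and let $\theta$ be the smallest value for which it fails. Then $\theta<1$. Let $K$ be the union of the components of $\{\Theta_E\le\theta\}$ that miss $V$. By the choice of $\theta$, we have $\Theta_E=\theta$ on $K$.

Apply Theorem \ref{th:center} to the open complement of the other components of $\{\Theta_E\le\theta\}$. The center lies in $K$. It is therefore closed in the whole model and disjoint from $V$, and the blow-up extends.

The blow-up leaves the other components unchanged and creates no point with $\Theta_E<\theta$. So either $\theta$ increases, or the new $K$ lies over the old one. In both cases $\max_K\inv$ drops. After finitely many steps we reach a model $Y$ that satisfies (5).

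\textbf{Step 3. The boundary.} The strict transform $B_Y$ of $B$ is Cartier, because each exceptional divisor is Cartier and normal. Suppose that $B_Y\ne\emptyset$, and let $\theta$ be the minimum of $\Theta_E$ on it.

Let $\Theta'_E$ be the density computed without $B_Y$. Off $B_Y$ it equals $\Theta_E$. On $B_Y$ it is strictly larger, since $B_Y$ lowers the log discrepancy of the valuation that computes $\Theta'_E$. Hence $\{\Theta_E\le\theta\}$ is the disjoint union of the closed sets $\{\Theta'_E\le\theta\}$ and $B_Y\cap\{\Theta_E\le\theta\}$. The second set is nonempty and misses $V$, which contradicts (5).

Thus $B_Y=\emptyset$, and $Y\smallsetminus V$ is the union of the $E_j$. This proves (1)--(3). By (5) we have $\Theta_E\ge\theta_0$, and (4) follows from Lemma \ref{l:semi}.
\end{proof}

\subsection{Compactification}
Taking for $X$ a Nagata completion, or a projective closure, we obtain the following.

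\begin{theorem}\label{th:comp}
Every complex klt pair $(V,\Delta)$ is a dense open substack of a proper klt stack with the same smallest density and with a boundary as in Theorem \ref{th:main}. If $V$ is quasi-projective, the coarse space can be taken projective.\qed
\end{theorem}

\section{K-semistable cones}\label{s:cones}

\subsection{Stable degeneration}
A \emph{cone} is a finitely generated algebra $S=\bigoplus_{d\ge0}S_d$, graded by real numbers, with $S_0=\CC$ and with homogeneous ideals $J_0=0,J_1,\dots,J_r$. Derivations of a cone are always assumed to be homogeneous and to preserve every $J_i$.

At a point $x$ of an $n$-dimensional klt pair, the infimum defining $\Theta(x)$ is attained by a quasi-monomial valuation, unique up to scaling \cite{Bl,Xu,XZ1}. We denote it by $v_x$ and scale it so that $A(v_x)=n$. A cone is \emph{K-semistable} if $\Spec S$, with the ideals $J_i$, is a klt pair and its grading defines the valuation $v_o$ at the vertex $o$. We allow $S=\CC$, with density $1$.

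A \emph{family of klt singularities} is a flat morphism to a normal base $T$, with a section and with ideals $I_i$ whose quotients are flat. We require that the fibers are klt pairs near the section and that $K_{/T}+\Delta$ is $\QQ$-Cartier. We use the following results.

\begin{enumerate}
\item[(K1)] The ring $\gr_{v_x}\cO_{X,x}$, with the initial ideals of the $I_i$, is a K-semistable cone of density $\Theta(x)$ \cite{LX,XZ2}. Conversely, a valuation centered at $x$ whose graded ring is an $n$-dimensional K-semistable cone equals $v_x$ \cite[Theorem 1.3]{LX}. In particular, $v_x$ and $\Theta(x)$ depend only on the completion at $x$.
\item[(K2)] $\Theta(x)\le1$, with equality exactly at the smooth points outside $\Delta$ \cite{LiuX}.
\item[(K3)] In a family of klt singularities the density is lower semicontinuous \cite{BL}.
\item[(K4)] If the density is constant in a family, then the valuation ideals of the minimizers are the fibers of ideals whose quotients are flat over the base \cite{Ch}.
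\item[(K5)] The K-semistable cones of dimension $n$ and density at least $\epsilon>0$, with their divisors, are fibers of finitely many families of klt singularities with fiberwise torus actions inducing the gradings. Their densities form a finite set \cite[Theorems 1.1, 1.2]{XZ3}.
\end{enumerate}
In (K5) the coefficients are nonnegative integral combinations of the $\kappa_i$ and are less than $1$, so they lie in a finite set.

We also use inversion of adjunction \cite[Theorem 5.50]{KM} in the following form. Suppose that $K_X+\Delta$ is $\QQ$-Cartier, that all $V(I_i)$, $i\ge0$, are flat over a smooth base, and that the fiber through $x$ is klt. Then, near $x$, the preimages of smooth subvarieties of the base are klt.

\subsection{Derivations of negative degree}
Taylor's formula gives the following lemma, over any base ring containing $\QQ$.

\begin{lemma}\label{l:split}
Let $\partial_j$ be commuting derivations of negative degree of a cone $S$, and let $u_j$ be homogeneous elements with $\partial_iu_j=\delta_{ij}$. Let $K$ be the common kernel of the $\partial_j$. Then $S=K[u]$ and $J_i=(J_i\cap K)[u]$. The projection $S\to K$ with kernel $(u)$ is
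$$\pi(f)=\sum_\gamma(-u)^\gamma\partial^\gamma f/\gamma!.$$
\end{lemma}

\begin{lemma}\label{l:cone}
\begin{enumerate}
\item A cone $S$ is K-semistable if and only if $S[u]$, with $\deg u=1$, is K-semistable. The two cones then have the same density.
\item In a K-semistable cone $S$ all positive degrees are at least $1$. A nonzero derivation of negative degree has degree $-1$ and does not vanish on $S_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $n=\dim S>0$. By uniqueness, the minimizer on $\Spec S\times\bA^1$ is invariant under scaling of $u$. So it has the form $\sum f_mu^m\mapsto\min(v(f_m)+ma)$, and its normalized volume is $(A(v)+a)^{n+1}\vol(v)/a$. For fixed $v$ this is smallest at $a=A(v)/n$, where it equals $(n+1)^{n+1}n^{-n}A(v)^n\vol(v)$. Hence $v=v_o$ and $a=1$.

(2) Let $\partial$ have negative degree and take values in the maximal ideal. Then $\exp\partial$ is an automorphism of the pair that fixes the vertex, so it preserves $v_o$. But it lowers the value of any homogeneous $f$ with $\partial f\ne0$. Hence $\partial=0$.

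Applying this to $f\,\partial/\partial u$ on $S[u]$ shows that positive degrees are at least $1$. Now let $\partial\ne0$ have degree $-e<0$. It sends some element of $S_e$ to $1$, so $e\ge1$. The derivation $u\partial$ of $S[u]$ takes values in the maximal ideal, so $1-e\ge0$.
\end{proof}

\subsection{Hilbert series}
For a cone $S$ put $H(S)=(H_0,\dots,H_r)$, where
$$H_i=(1-\zeta)^{\dim S}\sum_d\dim(S/J_i)_d\,\zeta^d.$$
We compare series by their first differing coefficient, and tuples lexicographically. Adjoining a variable of degree $1$ does not change $H$.

\begin{lemma}\label{l:finite}
Consider the K-semistable cones of dimension at most $n$ and density at least $\epsilon$.
\begin{enumerate}
\item They are all quotients of one graded polynomial ring.
\item Their values of $H$ are well ordered. For a given $H$, the degrees of the generators and relations of all the $S/J_i$ are bounded.
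\end{enumerate}
\end{lemma}
\begin{proof}
(1) In a connected family from (K5), the log discrepancy and the volume of a grading induced by the torus do not depend on the fiber. So the minimizing grading is the same for all K-semistable fibers. There are finitely many families, and each is of finite type.

(2) Pass to initial monomial ideals in the ring from (1). Antichains of monomial ideals are finite \cite{Ma}, and ascending chains stabilize. So every infinite sequence of monomial ideals has a term that contains a later one. This excludes an infinite decreasing sequence of Hilbert series. It also shows that only finitely many monomial ideals have a given series, which bounds the degrees of the relations.
\end{proof}

\section{Frames and the invariant}\label{s:frames}

In this section $x$ is a point of a klt pair with boundary, and $\cO=\widehat\cO_{X,x}$. We write $v_x$ for the minimizer on the stratum $N_x$, and $\gr v_x$ for its cone.

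\subsection{Frames}
Consider generators $z$ of the maximal ideal of $\cO$, called \emph{variables}, which include one equation for each $E_j$ through $x$. These equations are the \emph{boundary} variables, and the others are \emph{free}. Weights $\mu\ge0$ on the variables define a filtration, whose $d$-th step is generated by the monomials of weight at least $d$. We write $y$ for the free variables of weight at least $1$, and $w$ for all the remaining variables.

\begin{definition}
The weighted variables form a \emph{frame} if there is a K-semistable cone $R$, a graded quotient of $\CC[y]$, such that the following hold for each $i\ge0$.
\begin{enumerate}
\item[(F1)] The monomials $y^\beta w^\gamma$, with $y^\beta$ in a monomial basis $\cB_i$ of $R/J_i$, form a topological basis of $\cO/I_i$.
\item[(F2)] If $f\in\CC[y]$ is homogeneous of degree $d$ and vanishes in $R/J_i$, then
$$f(y)\equiv\sum c_\alpha z^\alpha\pmod{I_i},$$
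where each $z^\alpha$ has weight at least $d$, and none is a monomial of weight $d$ in $y$ alone.
\end{enumerate}
\end{definition}

It suffices to check (F2) on generators $f$ of the kernels of $\CC[y]\to R/J_i$. We fix such generators and call them the \emph{relations}.

\begin{lemma}\label{l:orth}
Let $\lambda\ge0$ be weights for which every $\mu$-homogeneous polynomial in $y$ is homogeneous. Suppose that in the expansion of each relation $f$, all monomials have $\lambda$-weight at least that of $f$. Then the basis {\rm(F1)} is orthogonal for $\lambda$. That is, the $d$-th step of the $\lambda$-filtration on $\cO/I_i$ consists of the series in basis monomials of $\lambda$-weight at least $d$.
\end{lemma}
\begin{proof}
A monomial in $y$ is a combination of elements of $\cB_i$ and of multiples of relations, all of the same degree. Substitute the expansions (F2) for the relations. This rewrites any monomial in terms of basis monomials and new monomials, without lowering the $\lambda$-weight.

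Now give $y$ its weight $\mu$, and give $w$ a weight larger than the degrees of all relations. For these auxiliary weights the new monomials are strictly heavier. So repeated substitution converges.
\end{proof}

For $b>0$ define
$$\mu^b=\max(\mu,b)\ \text{ on boundary variables},\qquad
\mu^b=\max(\mu,\min(b,1))\ \text{ on free variables}.$$
Let $G_b$ be the filtration defined by $\mu^b$, and let $S_b=\gr_{G_b}\cO$, with the initial ideals of the $I_i$. A variable is \emph{raised} at $b$ if $\mu^b>\mu$, and \emph{idle} at $b$ if $\mu^b=b>\mu$. The two notions agree for $b\le1$. For $b>1$ only boundary variables can be idle.

Lemma \ref{l:orth} applies to $\mu^b$. The initial forms of the equations (F2) contain no raised variable, and they suffice for the rewriting in its proof. Hence
\begin{equation}\label{e:S}
S_b=C_b[\text{raised variables}],
\end{equation}
where $C_b$ is the cone defined by these initial forms in the other variables. Moreover, each $S_b/J_i$ is free over $\CC[w]$ with fiber $R/J_i$.

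Modulo the boundary variables, the weights $\mu^1$ give the graded ring $R[\text{free }w]$. By Lemma \ref{l:cone} and (K1), they therefore define $v_x$.

\subsection{Maximal frames}
A \emph{translation} of $S_b$ or $C_b$ is a derivation of degree $-b$ that kills all boundary variables but at most one, and sends that one to a constant. Let $T_b$ be the span of the translations of $S_b$.

\begin{definition}
The \emph{critical values} of a frame are $1$ and the positive weights of the variables $w$. The frame is \emph{maximal above $a$} if $C_b$ has no nonzero translation for every critical value $b>a$. It is \emph{maximal} if it is maximal above $0$.
\end{definition}

\begin{lemma}\label{l:der}
Let a frame be maximal above $a>0$, and put $a^\circ=\min(a,1)$.
\begin{enumerate}
\item A nonzero derivation of $S_a$ of negative degree that kills the boundary variables has degree $-a^\circ$. It is nonzero on some free variable of $\mu^a$-weight $a^\circ$.
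\item If the frame is maximal, then $T_a$ is spanned by the partial derivatives in the idle variables.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $w'$ be a part of $w$, and let $\partial\ne0$ be a derivation of $S_a$ that kills $w'$. Every $S_a/J_i$ is free over $\CC[w']$. So the term of $\partial$ of lowest order in $w'$ has the form $\sum w'^\gamma\partial_\gamma$, where the $\partial_\gamma$ are derivations of the cone $S_a/(w')$, not all zero.

Let $\partial$ be as in the statement. If $a\ge1$, take for $w'$ the boundary variables. Then $S_a/(w')=\gr v_x$, so a nonzero $\partial_\gamma$ has degree $-1$ by Lemma \ref{l:cone}. As $w'$ has weights at least $1$, this forces $\gamma=0$. The claim now follows from Lemma \ref{l:cone}.

If $a<1$, take for $w'$ the variables of $\mu^a$-weight $a$. Since $S_a$ has no positive degrees below $a$, the derivation $\partial$ kills $w'$ unless it has degree $-a$. So it suffices to show that $\partial w'=0$ is impossible.

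We have $S_a/(w')=C_c$, where $c\le1$ is the smallest critical value above $a$. If $\partial w'=0$, we get a nonzero derivation $\partial_\gamma$ of $C_c$ of negative degree that kills the boundary variables. By descending induction on the critical values, (1) holds for $S_c$. So $\partial_\gamma$ has degree $-c$ and is a translation, contrary to maximality.

(2) The cone $C_a$ has no nonzero translation. For critical $a$ this is the definition. For other $a$ it follows from (1), because no variable $w$ of $C_a$ has weight $a$.

So a translation $\partial$ of $S_a$ maps $C_a$ into the ideal of the raised variables. Subtract $\sum\partial(u)\,\partial/\partial u$, summed over the idle variables $u$. The difference kills the boundary variables and all variables of weight $a$. It vanishes by (1).
\end{proof}

For a maximal frame let $K_a\subset S_a$ be the common kernel of $T_a$. It is generated by the variables that are not idle. The ring $K_a$ and the set of idle boundary divisors are determined by the filtration $G_a$.

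\subsection{Uniqueness}
A \emph{bound} for a frame at $a$ is a pair $(\Gamma,D)$ of the following kind. The monoid $\Gamma\subset\mathbb R_{\ge0}$ is finitely generated and contains $1$, the weights of $y$, and the critical values $\ge a$. The number $D$ is at least as large as all these numbers and the degrees of the relations. Put
$$\Omega=\{(\gamma-\gamma')/m>0\ :\ \gamma,\gamma'\in\Gamma,\ \gamma\le D,\ m=1,2,\dots\}.$$
This set contains $1$ and has only finitely many elements above any positive number. Let $a^-$ be its largest element below $a$. For $d,\gamma\in\Gamma$ with $d\le D$, and for integers $m\ge0$, we then have
\begin{equation}\label{e:gap}
\gamma+ma>d\quad\Longrightarrow\quad\gamma+ma^-\ge d.
\end{equation}

The next lemma says that $G_a$ determines $G_b$ for $b$ slightly below $a$.

\begin{lemma}\label{l:lower}
Consider a maximal frame with a bound $(\Gamma,D)$ at $a$. Let $z'$ be lifts of homogeneous generators of $K_a$ with degrees in $\Gamma\cap(0,D]$. Let $u'$ be lifts of elements of degree $a$ such that $S_a=K_a[u']$, chosen to include equations of the idle boundary divisors.

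Then no critical value lies in $(a^-,a)$. For $a^-\le b\le a$, the filtration $G_b$ is defined by giving $z'$ its degrees and $u'$ the weight $b$.
\end{lemma}
\begin{proof}
Let $c$ be the largest critical value below $a$, if there is one. If $c\ne1$, some variable $w$ has weight $c$. By maximality it occurs in an equation of $C_c$. This gives $d=\gamma+mc$, where $d$ is the degree of a relation, $\gamma\in\Gamma$ and $m\ge1$. Hence $c\in\Omega$ in all cases, and $c\le a^-$.

Therefore the second claim holds for the variables of the frame. It remains to show that any two choices $(z',u')$ and $(z'',u'')$ define the same filtration at $b$.

An element of $z''$ of degree $d$ is a polynomial of weight $d$ in $z'$, plus a series in monomials in $(z',u')$ whose weight at $a$ exceeds $d$. By \eqref{e:gap}, their weight at $b$ is at least $d$. If $a\le1$, the elements of $u''$ have weight at least $b$, because the whole maximal ideal does. If $a>1$, they are unit multiples of elements of $u'$. So one filtration is contained in the other, and we conclude by symmetry.
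\end{proof}

\begin{proposition}\label{p:unique}
All maximal frames at $x$ define the same filtrations $G_b$, $b>0$. They also define the same filtration $G_0$ with weights $\mu$.
\end{proposition}
\begin{proof}
Take a pair $(\Gamma,D)$ that is a bound for two given frames at every $a$. For $a>D$ the two filtrations $G_a$ agree. Indeed, both induce $v_x$ on the stratum, and the boundary equations have larger weight than all free variables.

By Lemma \ref{l:lower}, agreement at $a$ implies agreement on $[a^-,a]$. Iterating, we get agreement for all $b>0$. Finally, $G_0^d=\bigcap_bG_b^d$, because ideals of $\cO$ are closed.
\end{proof}

\subsection{Existence}

\begin{proposition}\label{p:exist}
There is a maximal frame at $x$ with prescribed boundary equations, in which $y$ is a minimal system of generators of $R$.
\end{proposition}
\begin{proof}
Let $D\ge1$ bound the degrees of the generators and relations of $\gr v_x$ and of its quotients by the $J_i$. Take lifts of minimal generators of $\gr v_x$, and give the boundary equations a weight $a>D$. This is a frame, since the boundary equations form a regular sequence on each $\cO/I_i$.

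\textbf{The inductive step.} Suppose that we have a frame with $\mu=\mu^a$ which is maximal above $a$. By Lemma \ref{l:der}(1), a translation of $S_a$ is determined by its values on the variables of weight $a$. Any two translations commute, since their bracket has degree $-2a$ and kills the boundary variables.

So $T_a$ has a basis $\partial_j$ dual to some variables $u_j$ of weight $a$, where $\partial_j$ kills all boundary variables other than $u_j$. For $a>1$ the $u_j$ are boundary variables. By Lemma \ref{l:split}, $S_a=K[u]$. Replace every other variable $z$ by a homogeneous polynomial in the variables that represents $\pi(z)$ and is congruent to $z$ modulo $u$. The boundary variables do not change. Let $\Gamma$ be generated by $1$ and the weights of the variables other than $u$, and give $u$ the weight $a^-$.

We check that this is a frame. If $a\ne1$, we keep $R$. If $a=1$, the free $u_j$ pass from $y$ to $w$. Their derivations split $R$ as a polynomial ring over a cone, which is K-semistable by Lemma \ref{l:cone}. This cone is the new $R$.

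In both cases the new $w$ is a regular sequence on $S_a/J_i$, with quotient the new $R/J_i$. So the new monomials form a basis of $S_a/J_i$. This gives (F1), with a basis that is orthogonal for $G_a$.

Expand a relation $f(y)$ of degree $d$ in this basis. For the old weights, all terms have weight at least $d$. The part of weight $d$ is the expansion of an element of $K$ that vanishes in $R/J_i$. So it contains no $u$ and no term in $y$ alone. By \eqref{e:gap}, condition (F2) holds when $u$ has weight $a^-$.

The new $C_a$ is $K$, which has no nonzero translation. For $b>a$, the old $C_b$ is isomorphic to the new one or to a polynomial ring over it. So the new frame is maximal above $a^-$, and the step can be repeated.

\textbf{The limit.} Once $a<1$, the set of variables $u$ can only shrink. So this set and $\Gamma$ eventually stabilize, and $a$ tends to $0$. From then on a variable $z$ is changed by monomials $z^\alpha u^\gamma$ with $a|\gamma|=\mu(z)-\mu(z^\alpha)>0$. As $\Gamma$ is discrete, $|\gamma|$ tends to infinity, and the variables converge.

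Fix $b>0$. The late changes do not affect the initial forms in $S_b$. So the limit monomials form an orthogonal basis for $G_b$, and the terms in the expansion of a relation of degree $d$ have $\mu^b$-weight at least $d$. This holds for every $b>0$. Hence the limit variables, with weight $0$ on $u$, form a frame. It has the same cones $C_b$ as the late approximations, so it is maximal.
\end{proof}

\subsection{The invariant}
Take a maximal frame at $x$. For $b>0$ let $q_b$ be the number of boundary variables of weight $b$. Let $p_b$ be the number of free variables of weight $b$ if $b<1$. Put $p_1=\dim R$, and $p_b=0$ for $b>1$. By Lemma \ref{l:der}(2) and Proposition \ref{p:unique}, these numbers do not depend on the frame. Define
$$\inv(x)=\Big(1/\Theta_E(x),\ H(\gr v_x),\ (-p_b,-q_b)_{b>0}\Big).$$
Two values of the last entry are compared lexicographically at the largest $b$ where they differ.

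\begin{lemma}\label{l:inv}
The invariant is unchanged by taking the product with $\bA^1$, with or without the boundary divisor $0\in\bA^1$. Hence it is preserved by smooth pull-back. Its values in dimension $n$ are well ordered.
\end{lemma}
\begin{proof}
Adding a variable of weight $0$ to a maximal frame gives a maximal frame of the product. A smooth morphism is formally such a projection.

In a nonincreasing sequence of values, the first two entries stabilize by (K5) and Lemma \ref{l:finite}. That lemma then provides a common $D$ and a common monoid for the weights of $y$. Suppose that $(p_b,q_b)$ has stabilized for $b\ge a$; this is true for $a>D$.

The next $b<a$ with $(p_b,q_b)\ne(0,0)$ lies in a fixed set $\Omega$, by the proof of Lemma \ref{l:lower}. It cannot decrease along the sequence, so it stabilizes. So do $p_b$ and $q_b$, which are at most $n$. Since $\sum(p_b+q_b)\le n$, at most $n$ such steps are needed.
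\end{proof}

\section{Canonical desingularization of klt pairs}\label{s:global}

\subsection{The maximal locus}
The strata $N_x$ change dimension as $x$ moves, so we first put them into one flat family. Let $X$ be affine of dimension $n$, with $E_j=V(t_j)$. For a morphism $T\to X$, consider on $X\times\bA^k\times T$ the functions
\begin{equation}\label{e:tau}
\tau_j(x,s,x_0)=t_j(x)-s_jt_j(x_0)
\end{equation}
and the section $x=x_0$, $s=(1,\dots,1)$.

If $t_j(x_0)=0$, then $\tau_j=t_j$ on the fiber over $x_0$. Otherwise $\tau_j$ can replace $s_j-1$ as a coordinate. So the germ of this fiber, with the boundary $\tau$, is the product of the germ of $(X,E)$ at $x_0$ with $k$ lines, some of which carry a boundary. By Lemma \ref{l:inv}, its invariant is $\inv(x_0)$.

The $\tau_j$ form a regular sequence on each fiber, also modulo each $I_i$. So for normal $T$, the locus $\tau=0$ is a family of klt singularities of dimension $n$.

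\begin{lemma}\label{l:semi}
The function $\Theta_E$ is lower semicontinuous and takes finitely many values. Every $E_J$ through $x$ has density at least $\Theta_E(x)$ at $x$.
\end{lemma}
\begin{proof}
Semicontinuity follows from (K3) with $T=X$. By Noetherianity the minimum is attained, so (K5) gives finiteness.

For the last claim, let $j$ run over the $m$ indices with $x\in E_j$ and $j\notin J$. The equations $t_j=\lambda s_j$ in $E_J\times\bA^m$ define a family over the $\lambda$-line. Its general fiber is $E_J$, and its special fiber is $N_x\times\bA^m$. Apply (K3) again.
\end{proof}

\begin{proposition}\label{p:closed}
The function $\inv$ attains its maximum on a closed subset $Z$. At $x\in Z$, every variable of positive weight of a maximal frame vanishes on the formal germ of $Z$.
\end{proposition}
\begin{proof}
We may assume that $X$ is affine and use the family \eqref{e:tau}. We maximize the entries of $\inv$ one after another, always giving $T$ the reduced structure.

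\textbf{Step 1. The first two entries.} Let $T$ be the normalization of the locus where $\Theta_E$ is smallest. By (K4), the valuation ideals of the strata are the fibers of ideals $\mathfrak a^d$, where $d$ runs through a discrete monoid. The fiberwise colengths of $\mathfrak a^d+I_i$ are upper semicontinuous. By Noetherianity, $H$ is maximal on a nonempty closed subset. We replace $T$ by this subset. Lemma \ref{l:finite} gives a common $D$ and a common monoid for the weights of $y$.

\textbf{Step 2. The last entry.} Say that $G_a$ is \emph{defined over $T$} if, locally on $T$, there are weighted functions vanishing on the section that define $G_a$ on every fiber. For $a>D$ this holds. One takes the $\tau_j$, together with lifts of bases of the graded pieces of $\mathfrak a^\bullet$ in positive degrees up to $D$.

Suppose that $G_a$ is defined over $T$ and that $(p_b,q_b)$ is constant on $T$ for $b>a$. Then the Hilbert series of the $S_a/J_i$ are constant. As $T$ is reduced, the graded ring $\cS$ of the family and its quotients by the initial ideals are flat over $T$. Their fibers are the $S_a/J_i$.

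The translations that kill all the $\tau_j$ form the fiberwise kernel of a map of vector bundles on $T$. So do those that kill all but one given $\tau_j$ of weight $a$. First replace $T$ by the closed subset where the first kernel has the largest dimension. Then pass to the closed subset where the largest number of the $\tau_j$ are idle. By Lemma \ref{l:der}(2), this maximizes $(-p_a,-q_a)$.

All these kernels now have locally constant dimension, so they are subbundles. In particular, the set of idle $\tau_j$ is locally constant. Locally on $T$ we get derivations $\partial_j$ and dual elements $u_j$ of $\cS$, as in Lemma \ref{l:split}, with the idle $\tau_j$ among the $u_j$.

All points of $T$ have a common bound $(\Gamma,D)$ at $a$. Apply $\pi$ to bases of the $\cS_d$ with $d\in\Gamma\cap(0,D]$, and lift the resulting elements and the $u_j$ to functions. By Lemma \ref{l:lower}, there are no critical values in $(a^-,a)$, and $G_{a^-}$ is defined over $T$.

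We repeat this step. The monoid $\Gamma$ has to be enlarged only finitely often, so $a$ tends to $0$. The nonempty closed sets $T$ stabilize. The image of the final $T$ in $X$ is closed, and it is the maximal locus $Z$.

\textbf{Step 3. Vanishing.} Let $\gamma:\Spec\CC[[\sigma]]\to T$ be an arc through a point over $x$. It suffices to show that a variable $f$ of weight $c>0$ vanishes on $\gamma$.

Choose $a$ from Step 2 smaller than all critical values. Pull back the filtration $G=G_a$ of the family to the ring
$$A=\widehat\cO_{X\times\bA^k,(x,1)}[[\sigma]].$$
The derivation $\partial=\partial/\partial\sigma$ preserves the ideals $I_iA$. If $\tau_j$ has positive weight at $x$, then it is not idle at the nearby points of $T$. So $t_j$ vanishes along $\gamma$, and $\partial\tau_j=0$.

We claim that $\partial G^d\subset G^{d-a}$ for all $d$. Otherwise $\partial$ induces a nonzero $\CC[[\sigma]]$-linear derivation of $\gr_GA$ of degree less than $-a$. It kills the $\tau_j$ of positive weight, as we just saw. It kills the other $\tau_j$ for degree reasons. By flatness, we can divide it by the highest possible power of $\sigma$ and reduce modulo $\sigma$. The resulting derivation of $S_a$ contradicts Lemma \ref{l:der}(1).

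Lift $f$ to $\tilde f\in G^c$. By the claim, $\partial^m\tilde f$ vanishes on the section for $m<c/a$. Let $g(\sigma',\sigma)$ be the value of $\tilde f$ at the point $(\gamma(\sigma'),1)$ of $X\times\bA^k$. Then $\partial_\sigma^mg$ vanishes on $\sigma'=\sigma$ for $m<c/a$. So $g$ is divisible by $(\sigma'-\sigma)^{\lceil c/a\rceil}$.

Hence $f(\gamma(\sigma'))=g(\sigma',0)$ has order at least $c/a$. Letting $a$ tend to $0$ gives $f\circ\gamma=0$.
\end{proof}

\subsection{Algebraic frames}
The weights may be irrational, so we need integral substitutes. For each value of $\inv$, choose once and for all a pair $(\Gamma,D)$ that is a bound at every $a>0$ for all the frames of Proposition \ref{p:exist} with this value. This is possible by Lemma \ref{l:finite}, because the value determines the critical values and the dimension, density and Hilbert series of $R$.

Choose also an additive map $\varphi:\Gamma\to\mathbb N$ such that
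\begin{equation}\label{e:phi}
\varphi(\gamma)<\varphi(\gamma')\quad\text{whenever }\gamma<\gamma'\text{ and }\gamma\le D.
\end{equation}
The monoid $\Gamma$ is discrete and generates a free abelian group. So a multiple of a close rational approximation to the inclusion $\Gamma\subset\mathbb R$ will do.

From now on, $z$ denotes only the variables of positive weight, and $u$ those of weight $0$.

\begin{proposition}\label{p:alg}
Every $x\in X$ has an affine \'etale neighborhood $U$ with weighted functions $(z,u)$ such that:
\begin{enumerate}
\item $M=V(z)$ is smooth. At every $x'\in M$, the functions $(z,u-u(x'))$ form a maximal frame, and $\inv(x')=\inv(x)$.
\item Put $\tilde z=z\,h^{-\varphi(\mu(z))}$ and $\cU=\Spec\cO_U[h,\tilde z]$. Then $\cU$ is a klt pair, on which $h=0$ and the strict transforms of the $E_j$ form a boundary. At every point $x'$ of $V(\tilde z,h)=M$, the functions $(\tilde z,u-u(x'),h)$, with $h$ of weight $0$, form a maximal frame with invariant $\inv(x)$.
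\end{enumerate}
\end{proposition}
\begin{proof}
\textbf{Step 1. Approximation.} Take a frame from Proposition \ref{p:exist} with algebraic boundary equations. For a relation $f$ of degree $d$, condition (F2) can be written as a finite sum
\begin{equation}\label{e:finite}
f(y)\equiv\sum_{\mu(z^\alpha)\ge d}g_\alpha z^\alpha\pmod{I_i},\qquad g_\alpha\in\cO,
\end{equation}
where $g_\alpha(x)=0$ if $z^\alpha$ is a monomial of weight $d$ in $y$ alone.

By Artin approximation \cite{Ar}, these equations have a solution on an \'etale neighborhood $U$ that agrees with the given one to high order and has the same boundary variables. The initial forms of the variables are then unchanged. So we still have a frame with the same cones $C_b$, and it is maximal.

\textbf{Step 2. Flatness.} Let $\gr_\varphi$ denote the graded ring for the weights $\varphi\circ\mu$, and let $w^+$ be the variables $w$ of positive weight. By \eqref{e:phi}, Lemma \ref{l:orth} applies to these weights. So $M$ is smooth at $x$ with coordinates $u$. After completion at $x$, the ring $\gr_\varphi(\cO_U/I_i)$ is free over $\CC[[u]][w^+]$ with basis $\cB_i$.

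By Nakayama's lemma, the surjection
$$\cO_M[z]\Big/\Big(f-\sum_{\mu(z^\alpha)=d}g_\alpha z^\alpha\Big)_f\longrightarrow\gr_\varphi(\cO_U/I_i)$$
is then an isomorphism at $x$. The algebras are finitely generated, and the flat locus is open and invariant under the grading. So we can shrink $U$ until $M$ is connected with \'etale coordinates $u$, these maps are isomorphisms, and both sides are flat over $\cO_M[w^+]$.

Setting $w^+=0$ gives a flat family of cones $R^{x'}$ over $M$, with $R^x=R$. The relations of $R^{x'}$ are
$$f^{x'}=f-\sum g_\alpha(x')z^\alpha,$$
summed over the monomials of weight $d$ in $y$ alone.

\textbf{Step 3. The space $\cU$.} Let $\tilde I_i=I_i[h^{\pm1}]\cap\cO_\cU$. Then $h$ is regular on $\cO_\cU/\tilde I_i$, with quotient $\gr_\varphi(\cO_U/I_i)$. So along $M$ all the $V(\tilde I_i)$ are flat over the affine space with coordinates $(u,\tilde w^+,h)$. The fiber of $\cU$ at $x'$ is the cone $R^{x'}$.

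The fiber at $x$ is normal. Every point of $h=0$ has a point of $M$ in the closure of its $\Gm$-orbit, and the locus $h\ne0$ is $U\times\Gm$. So, after shrinking $U$, the scheme $\cU$ is normal and $h=0$ is a prime divisor.

We may assume that $K_U+\Delta\sim_\QQ0$. Then $K_\cU+\Delta_\cU$ is $\QQ$-linearly equivalent to a multiple of the divisor $h=0$, so it is $\QQ$-Cartier. Now apply inversion of adjunction at $x$ and shrink $U$ again. We find that $\cU$ is klt with the stated boundary, and that the $R^{x'}$ form a family of klt singularities.

The log discrepancy and the volume of the grading of $R^{x'}$ do not depend on $x'$. By (K3), the density of $R^{x'}$ is at least that of $R$ for $x'$ near $x$. So the grading remains a minimizer, and we may assume that all the $R^{x'}$ are K-semistable.

\textbf{Step 4. The frames.} At $x'\in M\subset U$ we use the cone $R^{x'}$. A boundary variable of weight $0$ that does not vanish at $x'$ is regarded as free there. Condition (F1) follows from the flatness in Step 2, and (F2) for $f^{x'}$ follows from \eqref{e:finite}.

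For each of the finitely many critical values $b$, the cones $C_b$ form a flat family over $M$. In such a family the absence of translations is an open condition. So the frames are maximal near $x$. The density, the series $H$ and the weights are constant along $M$. This proves (1).

At $x'\in M\subset\cU$ we use $R^{x'}$ again. Condition (F1) follows from the flatness in Step 3. Dividing \eqref{e:finite} by $h^{\varphi(d)}$ gives
$$f(\tilde y)\equiv\sum g_\alpha h^{\varphi(\mu(z^\alpha))-\varphi(d)}\tilde z^\alpha\pmod{\tilde I_i}.$$
By \eqref{e:phi}, the exponents of $h$ are nonnegative, and they vanish exactly when $\mu(z^\alpha)=d$. So (F2) holds, and the cones $C_b$ are those of the frame at $x'\in U$. This proves (2).
\end{proof}

\subsection{The blow-up}

\begin{proof}[Proof of Theorem \ref{th:center}]
Part (1) is Lemma \ref{l:inv}. Let $Z$ be the maximal locus, let $x\in Z$, and take $U$ from Proposition \ref{p:alg}. Then $M\subset Z$. By Proposition \ref{p:closed}, we have $Z=M$ near $x$. This proves (2). We may assume that $M$ is the whole preimage of $Z$ in $U$.

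Consider the filtrations defined by $(z,\mu)$ on such charts. They are trivial off $Z$. At every point of $Z$ their completion is the filtration $G_0$, which is unique by Proposition \ref{p:unique}. So they glue to ideals $G_0^\gamma\subset\cO_X$.

Let $F^\bullet$ be the filtration generated by the ideals $G_0^\gamma$, placed in degree $\varphi(\gamma)$, for $\gamma\in\Gamma\cap[0,D]$. By \eqref{e:phi}, on each chart it is defined by the weights $\varphi\circ\mu$. So the space \eqref{e:rees} restricts to $\cU$ over $U$.

Let $X'$ be the weighted blow-up of $F^\bullet$. The filtration $G_0$ commutes with smooth pull-back, and $\Gamma$, $D$, $\varphi$ depend only on the maximal value $\iota$ of $\inv$. Hence the blow-up is functorial as claimed.

The morphisms $\cU\smallsetminus V(\tilde z)\to X'$ are smooth and cover the exceptional divisor. So $X'$ is a klt pair with the stated boundary. It remains to show that $\inv<\iota$ on $\cU\smallsetminus V(\tilde z)$. This is clear where $h\ne0$.

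The maximal locus $\mathcal Z$ of $\inv$ on $\cU$ is closed and $\Gm$-invariant. If it contains a point with $h=0$, it also contains the limit of its orbit. This limit lies in $M$, where $\inv=\iota$ by Proposition \ref{p:alg}(2). So the maximum on $\cU$ is $\iota$.

By Proposition \ref{p:closed}, the functions $\tilde z$ vanish on $\mathcal Z$ near $M$. By invariance, they vanish at every point of $\mathcal Z$ with $h=0$. Hence $\mathcal Z\subset V(\tilde z)$.
\end{proof}

\section{Comparison with classical resolution and with K-moduli}\label{s:compare}

\begin{example}
Let $q$ be a nondegenerate quadratic form and $g$ a general sextic in six variables. The hypersurface $X=V(q^2+g)\subset\bA^6$ is singular only at the origin. Hironaka's algorithm and that of \cite{ATW} both begin with the ordinary blow-up of this point. Its charts have equations $q^2+t^2g=0$, so it is not normal.

Instead, introduce the variable $y=q$ with weight $3$, and give the coordinates weight $1$. The graded ring is
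$$\CC[x_1,\dots,x_6,y]/(q,\ y^2+g).$$
This is the cone over the double cover of the four-dimensional quadric branched along a smooth sextic section. The double cover is a K\"ahler--Einstein Fano manifold \cite{AGP}, so the cone is K-semistable after rescaling the grading \cite{LX}.

Thus $X$ is klt, and these weights define a multiple of $v_0$. The cone has an isolated singularity, so it splits off no variable. Hence it gives the canonical center, and one blow-up resolves $X$.
\end{example}

\begin{remark}\label{r:proper}
Theorem \ref{th:comp} recovers the existence of limits of K-semistable Fano cones \cite{O1}. Let $\cS$ be a family of such cones of density $\theta$ over a smooth curve, with $\Delta=0$, and let $V$ be its total space. At a vertex $x$, the generators of $\cS$ and a parameter $u$ of weight $0$ on the curve form a frame. So $\gr v_x=\cS_x[u]$. By the torus action and semicontinuity, $\theta$ is the smallest density of $V$.

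In the compactification $Y$, the density equals $\theta$ along the closure of the vertex section. Cover this closure by a smooth complete curve. By (K4), the cones $\gr v_y$ form a flat family over this curve, which extends the pull-back of $\cS[u]$ over a dense open subset.

At any remaining point, multiply $\partial/\partial u$ by a power of a uniformizer so that it becomes regular and nonzero on the special fiber. By Lemmas \ref{l:split} and \ref{l:cone}, its kernel is a flat family of K-semistable cones that extends $\cS$.
\end{remark}

\section{Counterexample to equisingular compactification}\label{s:counter}

In Theorem \ref{th:main} one cannot require, as in the toroidal case, that every singularity of $Y$ already occurs on $V$.

\begin{example}
Let $F_c$ be a family of cubic forms in four variables over a smooth affine curve $C$, defining smooth cubic surfaces with nonconstant moduli. Let $V\subset\bA^4\times C$ be the hypersurface $F_c=0$. It is klt.

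Suppose that $V$ is dense in a proper stack $Y$, all of whose complete local rings occur on $V$. Then the singular locus of $Y$ is smooth and proper of dimension one, and $Y$ is a hypersurface of multiplicity three along it. The projectivized normal cones form a family of smooth cubic surfaces.

This gives a nonconstant morphism from a proper curve to the moduli space of smooth cubic surfaces. That space is affine, which is a contradiction.
\end{example}

\begin{thebibliography}{ABQTW}
\bibitem[ABQTW]{ABQTW} D. Abramovich, A. Belotto da Silva, M. H. Quek, M. Temkin, J. W\l odarczyk, \emph{Logarithmic resolution of singularities in characteristic 0 using weighted blow-ups}, arXiv:2503.13341.
\bibitem[AT]{AT} D. Abramovich, M. Temkin, \emph{Partial desingularization up to normal-crossings in characteristic 0 and 2}, arXiv:2602.15612.
\bibitem[ATW]{ATW} D. Abramovich, M. Temkin, J. W\l odarczyk, \emph{Functorial embedded resolution via weighted blowings up}, Algebra Number Theory 18 (2024).
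\bibitem[AGP]{AGP} C. Arezzo, A. Ghigi, G. P. Pirola, \emph{Symmetries, quotients and K\"ahler--Einstein metrics}, J. Reine Angew. Math. 591 (2006).
\bibitem[Ar]{Ar} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969).
\bibitem[BB]{BB} A. Belotto da Silva, E. Bierstone, \emph{Group-circulant singularities and partial desingularization preserving normal crossings}, arXiv:2602.09114.
\bibitem[BM]{BM} E. Bierstone, P. Milman, \emph{Resolution except for minimal singularities I}, Adv. Math. 231 (2012).
\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[Bl]{Bl} H. Blum, \emph{Existence of valuations with smallest normalized volume}, Compos. Math. 154 (2018).
\bibitem[BHLX]{BHLX} H. Blum, D. Halpern-Leistner, Y. Liu, C. Xu, \emph{On properness of K-moduli spaces and optimal degenerations of Fano varieties}, arXiv:2011.01895.
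\bibitem[BL]{BL} H. Blum, Y. Liu, \emph{The normalized volume of a singularity is lower semicontinuous}, J. Eur. Math. Soc. 23 (2021).
\bibitem[Ch]{Ch} Z. Chen, \emph{Stable degeneration of families of klt singularities with constant local volume}, arXiv:2405.19273.
\bibitem[Hi]{Hi} H. Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero}, Ann. of Math. 79 (1964).
\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Semi log resolutions}, arXiv:0812.3592.
\bibitem[KM]{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.
\bibitem[Li]{Li} C. Li, \emph{Minimizing normalized volumes of valuations}, Math. Z. 289 (2018).
\bibitem[LX]{LX} C. Li, C. Xu, \emph{Stability of valuations: higher rational rank}, Peking Math. J. 1 (2018); arXiv:1707.05561.
\bibitem[LiuX]{LiuX} Y. Liu, C. Xu, \emph{K-stability of cubic threefolds}, Duke Math. J. 168 (2019).
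\bibitem[Ma]{Ma} D. Maclagan, \emph{Antichains of monomial ideals are finite}, Proc. Amer. Math. Soc. 129 (2001).
\bibitem[Mc]{Mc} M. McQuillan, \emph{Very functorial, very fast, and very easy resolution of singularities}, Geom. Funct. Anal. 30 (2020); with G. Marzo, arXiv:1906.06745.
\bibitem[O1]{O1} Y. Odaka, \emph{Compact moduli of Calabi--Yau cones and Sasaki--Einstein spaces}, arXiv:2405.07939.
\bibitem[O2]{O2} Y. Odaka, \emph{Algebraic geometry of bubbling K\"ahler metrics}, arXiv:2406.14518.
\bibitem[W1]{W1} J. W\l odarczyk, \emph{Functorial resolution except for toroidal locus. Toroidal compactification}, Adv. Math. 407 (2022).
\bibitem[W2]{W2} J. W\l odarczyk, \emph{Functorial resolution by torus actions}, arXiv:2203.03090.
\bibitem[W3]{W3} J. W\l odarczyk, \emph{Resolution except for the normal-crossing locus and Galois actions}, arXiv:2602.14266.
\bibitem[Xu]{Xu} C. Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. 191 (2020).
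\bibitem[XZ1]{XZ1} C. Xu, Z. Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. 9 (2021).
\bibitem[XZ2]{XZ2} C. Xu, Z. Zhuang, \emph{Stable degenerations of singularities}, J. Amer. Math. Soc. 38 (2025).
\bibitem[XZ3]{XZ3} C. Xu, Z. Zhuang, \emph{Boundedness of log Fano cone singularities and discreteness of local volumes}, arXiv:2404.17134.
\end{thebibliography}
\end{document}
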